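\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cc}{\mathfrak{c}}
\numberwithin{equation}{section}

\begin{document}

\title[Lipschitz structure of $\ell_\infty$]
{\bf $\ell_\infty$ is not determined by its Lipschitz structure}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that $\ell_\infty$ is Lipschitz isomorphic to
$L_\infty(\{0,1\}^{\cc})$, a space which admits no one-to-one bounded linear
operator into $\ell_\infty$. Thus the uniqueness theorems of
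Heinrich--Mankiewicz and Johnson--Lindenstrauss--Schechtman for $\ell_p$,
$1<p<\infty$, fail at $p=\infty$. More generally, two infinite-dimensional
$L_\infty$-spaces over $\sigma$-finite measures are Lipschitz isomorphic if and
only if they have the same density character. We also show that no
infinite-dimensional injective space, and no dual space containing $c_0$, is
determined by its Lipschitz structure. The proof places the Lipschitz-free space
of one $L_\infty$-space inside the other and extends the barycenter map by
injectivity.
\end{abstract}

\keywords{Lipschitz isomorphisms, injective Banach spaces, Lipschitz-free spaces}

\subjclass{46B80, 46B26, 46B03}

\maketitle

\section{introduction}

All Banach spaces in this paper are real. A map $f:X\to Y$ between Banach spaces
is a \emph{Lipschitz embedding} if there are $a,b>0$ with
\begin{equation*}
 a\|x-y\|\leq\|f(x)-f(y)\|\leq b\|x-y\|,\;\forall\;x,y\in X.
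\end{equation*}
If such a map can be chosen onto, $X$ and $Y$ are \emph{Lipschitz isomorphic} and
we write $X\sim Y$. Linear isomorphism is denoted by $X\cong Y$. The space $Y$ is
\emph{determined by its Lipschitz structure} if $X\sim Y$ implies $X\cong Y$.

\emph{Lipschitz isomorphisms and linear isomorphisms}\quad
A basic task of nonlinear Banach space theory is to decide which classical spaces
are determined by their Lipschitz or uniform structure; see
\cite[Chapters 7 and 10]{BL} and the surveys \cite{GLZ,Ksurvey}. Heinrich and
Mankiewicz \cite{HM} proved that $\ell_p$ and $L_p[0,1]$ are determined by their
Lipschitz structure for $1<p<\infty$, and Godefroy, Kalton and Lancien \cite{GKL}
proved this for $c_0$. For $\ell_p$, much less than a Lipschitz isomorphism is
needed \cite{JLS}.

\begin{theorem}[Johnson--Lindenstrauss--Schechtman]
Let $1<p<\infty$. A Banach space which is uniformly homeomorphic to $\ell_p$ is
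linearly isomorphic to $\ell_p$.
\end{theorem}

In the other direction, Aharoni and Lindenstrauss \cite{AL} showed that a
nonseparable space $c_0(\Gamma)$ need not be determined by its Lipschitz
structure. Their tool was a quotient map with a Lipschitz right inverse and no
linear one. Separable spaces that are Lipschitz isomorphic without being linearly
isomorphic were constructed only recently \cite{OAI,Tanaka}.

\emph{Nonlinear embeddings and linear embeddings}\quad
Godefroy and Kalton \cite{GK} showed that a nonseparable weakly compactly
generated space does not embed linearly into its Lipschitz-free space, although it
does so isometrically. Sun and Zhang \cite{SZ} used the free space over a
snowflaked Hilbert space to obtain $\eps$-isometries of $\ell_2$ into a Schur
space, which can contain no linear copy of $\ell_2$. Nonlinear embeddings into
$\ell_\infty$ were studied by Kalton \cite{Kinf}. He proved that the free space
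over $\ell_\infty$ embeds linearly into $\ell_\infty$, and that coarse, uniform
and Lipschitz embeddability into $\ell_\infty$ coincide. These results concern maps
into $\ell_\infty$. For maps onto $\ell_\infty$, the endpoint case $p=\infty$ of
the uniqueness problem has, to our knowledge, remained open in both of its forms.

\begin{problem}\label{problem1}
If a Banach space is Lipschitz isomorphic to $\ell_\infty$, must it be linearly
isomorphic to $\ell_\infty$?
\end{problem}

\begin{problem}\label{problem2}
If a Banach space is uniformly homeomorphic to $\ell_\infty$, must it be linearly
isomorphic to $\ell_\infty$?
\end{problem}

Since $\ell_\infty\cong L_\infty[0,1]$ by a theorem of Pe{\l}czy\'nski \cite{P},
these are also the questions for $L_\infty[0,1]$. Our main theorem answers both
in the negative, and the counterexample is itself a classical dual space. Below,
$\cc=2^{\aleph_0}$, and $\{0,1\}^I$ carries the product of the uniform measures.

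\begin{theorem}\label{thm:main}
The space $X=L_\infty(\{0,1\}^{\cc})$ has the following two properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $X$ is Lipschitz isomorphic to $\ell_\infty$.
\item No bounded linear operator from $X$ to $\ell_\infty$ is one-to-one. In
particular, $X$ is not linearly isomorphic to any subspace of $\ell_\infty$.
\end{enumerate}
\end{theorem}

The new assertion is (i); part (ii) belongs to the linear theory of Rosenthal
\cite{R1}. Rosenthal classified the spaces $L_\infty(\mu)$, for finite $\mu$, up
to linear isomorphism by the density character $\dens L_1(\mu)$ of the predual.
Our method shows that their Lipschitz classification is the same as their
topological one.

\begin{theorem}\label{thm:class}
Let $\mu$ and $\nu$ be $\sigma$-finite measures such that $L_\infty(\mu)$ and
$L_\infty(\nu)$ are infinite-dimensional. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
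\item $L_\infty(\mu)$ and $L_\infty(\nu)$ are Lipschitz isomorphic.
\item $L_\infty(\mu)$ and $L_\infty(\nu)$ are homeomorphic.
\item $\dens L_\infty(\mu)=\dens L_\infty(\nu)$.
\item $(\dens L_1(\mu))^{\aleph_0}=(\dens L_1(\nu))^{\aleph_0}$.
\end{enumerate}
\end{theorem}

We can also identify all the injective spaces in the Lipschitz class of
$\ell_\infty$. For $a=1$, condition (iii) below says that $f$ is an
$\eps$-isometry.

\begin{theorem}\label{thm:inj}
For an infinite-dimensional injective Banach space $X$, the following are
equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $X$ is Lipschitz isomorphic to $\ell_\infty$.
\item $X$ is uniformly homeomorphic to $\ell_\infty$.
\item There are $a,\eps>0$ and a map $f:X\to\ell_\infty$ such that
\[
 a\|x-y\|-\eps\leq\|f(x)-f(y)\|\leq\|x-y\|+\eps,\;\forall\;x,y\in X.
\]
\end{enumerate}
\end{theorem}

Finally, that class contains spaces which are not injective.

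\begin{theorem}\label{thm:noninj}
There is a closed subspace $N$ of $\ell_\infty$, not complemented in $N^{**}$,
such that $Z\sim Z\oplus N$ for every Banach space $Z$ containing an isomorphic
copy of $\ell_\infty$. Consequently, no infinite-dimensional injective space, and
no dual space containing an isomorphic copy of $c_0$, is determined by its
Lipschitz structure.
\end{theorem}

We start from a scheme which goes back to \cite{GK,Kfree} and resembles that of
Sun and Zhang \cite{SZ}: a Lipschitz-free space supplies the nonlinear map, and a property
inherited by subspaces excludes a linear one. For them that property is the Schur
property. Here it is the existence of countably many functionals that separate
points. As our domain is nonseparable, its metric does not have to be snowflaked.
The additional step is to extend the barycenter map of the free space to all of
$\ell_\infty$, which turns an embedding into a bijection. No set-theoretic
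assumption beyond ZFC is used.

\section{preliminaries}

Finite direct sums carry the maximum norm, and $\ell_\infty(X)$ is the space of
bounded sequences in $X$. Clearly $X\sim Y$ implies $X\oplus Z\sim Y\oplus Z$.

For a Banach space $X$, let $\Lip_0(X)$ be the space of real Lipschitz functions
on $X$ that vanish at $0$, normed by the Lipschitz constant. The point evaluations
$\delta(x)$, $x\in X$, span a subspace of $\Lip_0(X)^*$ whose closure is the
\emph{Lipschitz-free space} $\F(X)$. We need the following standard facts; see
\cite{GK}.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F1} The map $\delta:X\to\F(X)$ preserves distances. If $Y$ is a Banach
space and $\Phi:X\to Y$ is Lipschitz with $\Phi(0)=0$, there is a linear operator
$J:\F(X)\to Y$ with $J\circ\delta=\Phi$ and $\|J\|=\Lip(\Phi)$. For $\Phi=Id_X$
this operator is the \emph{barycenter map} $\beta:\F(X)\to X$.
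\item\label{F2} If there is a Lipschitz embedding of $X$ into $Y$, then $\F(X)$ is
linearly isomorphic to a subspace of $\F(Y)$.
\end{enumerate}

A Banach space $X$ is \emph{injective} if every bounded operator from a subspace
of a Banach space $Y$ into $X$ has a bounded linear extension to $Y$. Equivalently,
$X$ is isomorphic to a complemented subspace of some $\ell_\infty(\Gamma)$. The
second description shows that $\ell_\infty(X)$ is injective whenever $X$ is. An
injective space is complemented in every space that contains it. For every
$\sigma$-finite measure $\mu$, the space $L_\infty(\mu)$ is order complete and
therefore injective; see \cite[Section 4.3]{AK}.

For an infinite set $I$, let $\mu_I$ be the product measure on the product
$\sigma$-algebra of $\{0,1\}^I$, and put
\[
 E_I=L_\infty(\{0,1\}^I,\mu_I).
\]
Up to linear isometry, $E_I$ depends only on the cardinality of $I$. Every
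measurable function on $\{0,1\}^I$ depends on countably many coordinates. A
\emph{cylinder} is a set obtained by prescribing finitely many coordinates.

Let $\kappa$ be an infinite cardinal. Each cylinder in $\{0,1\}^\kappa$, with its
normalized measure, is a copy of $\{0,1\}^\kappa$. The whole space is a disjoint
union of two cylinders. Up to a null set it is also a disjoint union of infinitely
many cylinders, according to the position of the first $1$ along a fixed sequence
of coordinates. Hence, isometrically,
\begin{equation}\label{eq:sum}
 E_\kappa\cong E_\kappa\oplus E_\kappa\cong\ell_\infty(E_\kappa).
\end{equation}

The \emph{essential range} of $(f_1,\dots,f_k)$, where $f_i\in E_I$, is the set of
points of $\R^k$ all of whose neighbourhoods have preimage of positive measure. It
is compact, and $\|f_i-f_j\|$ is the maximum of $|r_i-r_j|$ over its points $r$.

We shall use three classical theorems.

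\begin{theorem}[Rosenthal \cite{R1,R2}]\label{thm:R}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\mu$ is $\sigma$-finite, $L_\infty(\mu)$ is infinite-dimensional and
$\kappa=\dens L_1(\mu)$, then $L_\infty(\mu)\cong E_\kappa$.
\item Every infinite-dimensional injective space has a subspace isomorphic to
$\ell_\infty$.
\end{enumerate}
\end{theorem}

Part (a) is stated in \cite{R1} for finite measures. This is no restriction, since
a $\sigma$-finite measure is equivalent to a finite one. It includes
Pe{\l}czy\'nski's isomorphism $\ell_\infty\cong E_{\aleph_0}$, which is the only
case needed for Theorem~\ref{thm:main}.

\begin{theorem}[Yosida--Hewitt \cite{YH}]\label{thm:YH}
Let $\mu$ be a finite measure. Every bounded functional on $L_\infty(\mu)$ has the
form $f\mapsto\int fg\,d\mu+\theta(f)$, where $g\in L_1(\mu)$ and $\theta$ has the
following property: for each $\eta>0$ there is a set $D$ with $\mu(D)<\eta$ such
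that $\theta(f)=0$ whenever $f$ vanishes on $D$.
\end{theorem}

\begin{theorem}[Lindenstrauss \cite{L}]\label{thm:L}
Let $N$ be a closed subspace of a Banach space $Y$. If there is a Lipschitz
retraction of $Y$ onto $N$, and $N$ is complemented in $N^{**}$, then $N$ is
complemented in $Y$.
\end{theorem}

A proof of the last theorem can also be found in \cite[Chapter 7]{BL}.

\section{The counterexample}

Throughout this section $\kappa$ is an infinite cardinal and
\[
 \lambda=\kappa^{\aleph_0}.
\]
The counterexample is the case $\kappa=\aleph_0$, $\lambda=\cc$.

Our first lemma is a metric counterpart of the theorem of Dow and Stepr\=ans
\cite{DS} that the measure algebra of $\{0,1\}^{\cc}$ is $\sigma$-linked. The two
successive approximations of the set $A$ in the proof are adapted from the usual
proof of that theorem.

\begin{lemma}\label{lem:isometry}
There is a distance-preserving map $\Psi:E_\lambda\to E_\kappa$ with $\Psi(0)=0$.
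\end{lemma}

\begin{proof}
Let $I=\kappa^{\N}$, so that $|I|=\lambda$, and write $\mu=\mu_I$. For
$z\in\{0,1,2,3\}^I$, a finite set $F\subseteq I$ and $f\in E_I$, put
\begin{align*}
 C(z,F)&=\big\{t\in\{0,1\}^I:\ t(i)=z(i)\text{ for all }i\in F
          \text{ with }z(i)\in\{0,1\}\big\},\\
 m(f,z,F)&=\frac1{\mu(C(z,F))}\int_{C(z,F)}f\,d\mu .
\end{align*}
Thus the symbols $2$ and $3$ leave a coordinate free. For $n\geq1$ define
\begin{equation}\label{eq:supinf}
 \varphi_n(f,z)=\sup_{|F|\leq n}\ \inf_{|G|\leq n}\ m(f,z,F\cup G),
\end{equation}
where $F$ and $G$ run over subsets of $I$. Each average is a functional of norm
one in $f$. Therefore $\varphi_n(0,z)=0$ and
\begin{equation}\label{eq:upper}
 |\varphi_n(f,z)-\varphi_n(g,z)|\leq\|f-g\|,\;\forall\;f,g\in E_I.
\end{equation}

Let $S$ be the set of nonempty finite sequences in $\kappa$, and let $\nu$ be the
product of the uniform measures on $\{0,1,2,3\}^S$. As $|S|=\kappa$, the space
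$L_\infty(\nu)$ is linearly isometric to $E_\kappa$. For $i\in I$, let $i|l\in S$
consist of the first $l$ terms of $i$. For $w\in\{0,1,2,3\}^S$ and $l\geq1$, define
$w_l\in\{0,1,2,3\}^I$ by $w_l(i)=w(i|l)$, and set
\[
 \Psi_{n,l}(f)(w)=\varphi_n(f,w_l).
\]
This function of $w$ is measurable. Indeed, $f$ depends only on the coordinates in
some countable set $I_0$, and then $m(f,z,F)=m(f,z,F\cap I_0)$ by independence. So
in \eqref{eq:supinf} it suffices to let $F$ and $G$ run over the countably many
finite subsets of $I_0$ of size at most $n$. For fixed $F$ and $G$, the number
$m(f,w_l,F\cup G)$ depends on finitely many coordinates of $w$.

By \eqref{eq:upper} and \eqref{eq:sum}, we may regard
$\Psi=(\Psi_{n,l})_{n,l\geq1}$ as a $1$-Lipschitz map of $E_I$ into $E_\kappa$ with
$\Psi(0)=0$. It remains to prove the lower estimate.

Fix $f,g\in E_I$ and $0<\eta<1$. Choose $(a,b)$ in the essential range of $(f,g)$
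with $|a-b|=\|f-g\|$. The set
\[
 A=\{t:\ |f(t)-a|<\eta,\ |g(t)-b|<\eta\}
\]
has positive measure and depends on countably many coordinates. By the martingale
convergence theorem there are a nonempty finite set $F_0\subseteq I$ and
$\sigma\in\{0,1\}^{F_0}$ such that the cylinder $C_0=\{t:t|_{F_0}=\sigma\}$
satisfies
\[
 \mu(C_0\setminus A)\leq\eta\,\mu(C_0).
\]
Put $n=|F_0|$. Next choose a finite set $F_1\supseteq F_0$ and a set $B$, depending
only on the coordinates in $F_1$, such that
\[
 \mu(A\,\triangle\,B)\leq\eta\,4^{-n}.
\]
Since $\mu(C_0)=2^{-n}$, we have $\mu(C_0\setminus B)\leq2\eta\,\mu(C_0)$.

Call $z\in\{0,1,2,3\}^I$ \emph{good} if $z=\sigma$ on $F_0$ and $z=2$ on
$F_1\setminus F_0$. Let $z$ be good, let $|G|\leq n$, and put $C=C(z,F_0\cup G)$.
Then $C=C_0\cap C'$, where $C'$ prescribes at most $n$ coordinates, all outside
$F_1$. Hence $\mu(C)\geq4^{-n}$, and $C'$ is independent of both $C_0$ and
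$C_0\setminus B$. It follows that $\mu(C\setminus B)\leq2\eta\,\mu(C)$, and so
\[
 \mu(C\setminus A)\leq\mu(C\setminus B)+\eta\,4^{-n}\leq3\eta\,\mu(C).
\]
We have $|f-a|<\eta$ on $A$ and $|f-a|\leq2\|f\|$ almost everywhere. Thus
\[
 |m(f,z,F_0\cup G)-a|\leq\eta+6\eta\|f\|\quad\text{whenever }|G|\leq n.
\]
Taking $F=F_0$ in \eqref{eq:supinf} now bounds $\varphi_n(f,z)$ from below. Taking
$G=F_0$, for each $F$, bounds it from above. Together these give
\[
 |\varphi_n(f,z)-a|\leq\eta+6\eta\|f\|.
\]
The same argument applies to $g$ and $b$. Consequently, for every good $z$,
\begin{equation}\label{eq:lower}
 |\varphi_n(f,z)-\varphi_n(g,z)|\geq\|f-g\|-2\eta-6\eta(\|f\|+\|g\|).
\end{equation}

Finally, take $l$ so large that the sequences $i|l$, $i\in F_1$, are distinct. The
set of $w$ for which $w_l$ is good then has measure $4^{-|F_1|}>0$. So
$\|\Psi_{n,l}(f)-\Psi_{n,l}(g)\|$ is at least the right-hand side of
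\eqref{eq:lower}. As $\eta$ was arbitrary, $\|\Psi(f)-\Psi(g)\|\geq\|f-g\|$.
\end{proof}

The next lemma extends Kalton's embedding of $\F(\ell_\infty)$ into $\ell_\infty$
\cite{Kinf} to the spaces $E_\kappa$.

\begin{lemma}\label{lem:free}
The space $\F(E_\kappa)$ is linearly isometric to a subspace of $E_\kappa$.
\end{lemma}

\begin{proof}
Put $\Omega=\{0,1\}^\kappa$. With the product measure on $\Omega^{\N}$, the space
$L_\infty(\Omega^{\N})$ is linearly isometric to $E_\kappa$. For $d\geq1$, consider
the $1$-Lipschitz functions $h:\ell_\infty^d\to\R$ with $h(0)=0$. Choose a
countable set $H_d$ of such functions which is dense among them for uniform
convergence on bounded sets. For $h\in H_d$ and $f\in E_\kappa$ define
\[
 \Phi_h(f)(t_1,t_2,\dots)=h\big(f(t_1),\dots,f(t_d)\big),\qquad t_l\in\Omega.
\]
Each $\Phi_h$ is a well-defined $1$-Lipschitz map of $E_\kappa$ into
$L_\infty(\Omega^{\N})$ that vanishes at $0$. By \eqref{eq:sum}, these countably
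many maps are the components of one $1$-Lipschitz map
$\Phi:E_\kappa\to E_\kappa$. By \ref{F1} there is an operator
$J:\F(E_\kappa)\to E_\kappa$ with $J\circ\delta=\Phi$ and $\|J\|\leq1$.

It suffices to prove $\|J\gamma\|\geq\|\gamma\|$ for
$\gamma=\sum_{i=1}^ka_i\delta(f_i)$. Put $f_0=0$, and choose
$u\in\Lip_0(E_\kappa)$ of norm at most one with
$\sum_{i=1}^ka_iu(f_i)=\|\gamma\|$. For each pair $0\leq i<j\leq k$, choose a point
$r$ in the essential range of $(f_0,\dots,f_k)$ with $|r_i-r_j|=\|f_i-f_j\|$. List
the chosen points as $r^1,\dots,r^d$, and set
\[
 v_i=(r^1_i,\dots,r^d_i)\in\ell_\infty^d,\qquad 0\leq i\leq k.
\]
Then $v_0=0$ and $\|v_i-v_j\|=\|f_i-f_j\|$ for all $i,j$. By McShane's extension
theorem, $v_i\mapsto u(f_i)$ extends to a $1$-Lipschitz function on
$\ell_\infty^d$. So, given $\eta>0$, some $h\in H_d$ satisfies
$|h(v_i)-u(f_i)|<\eta$ for all $i$.

The set of points $(t_1,t_2,\dots)\in\Omega^{\N}$ such that
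\[
 |f_i(t_l)-r^l_i|<\eta\qquad(0\leq i\leq k,\ 1\leq l\leq d)
\]
has positive measure, since the conditions on $t_1,\dots,t_d$ are independent and
each has positive probability. On this set $|\Phi_h(f_i)-u(f_i)|<2\eta$ for all
$i$. Hence
\[
 \|J\gamma\|\geq\Big\|\sum_{i=1}^ka_i\Phi_h(f_i)\Big\|
 \geq\|\gamma\|-2\eta\sum_{i=1}^k|a_i|.
\]
Letting $\eta\to0$ completes the proof.
\end{proof}

We now pass from embeddings to bijections. The change of variables in part (a) is
the one used in \cite{AL,GK}, and parts (b) and (c) follow Pe{\l}czy\'nski's
decomposition method.

\begin{lemma}\label{lem:split}
Let $X$ be an injective Banach space that admits a Lipschitz embedding into
$E_\kappa$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a bounded linear surjection $Q:E_\kappa\to X$ whose kernel $N$ is a
Lipschitz retract of $E_\kappa$ and satisfies $E_\kappa\sim N\oplus X$.
\item $E_\kappa\oplus X\sim E_\kappa$.
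\item If $X$ also has a subspace isomorphic to $E_\kappa$, then $X\sim E_\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \ref{F2} and Lemma~\ref{lem:free}, there is a linear isomorphic embedding
$J:\F(X)\to E_\kappa$. Since $X$ is injective, the operator
$\beta J^{-1}:J(\F(X))\to X$ extends to a bounded operator $Q:E_\kappa\to X$. The
map $s=J\circ\delta:X\to E_\kappa$ is Lipschitz, $s(0)=0$, and
\[
 Q(s(x))=\beta(\delta(x))=x,\;\forall\;x\in X.
\]
Thus $Q$ is onto, and $y\mapsto y-s(Qy)$ is a Lipschitz retraction of $E_\kappa$
onto $N=\ker Q$. The maps
\begin{align*}
 E_\kappa\to N\oplus X,&\qquad y\mapsto\big(y-s(Qy),\,Qy\big),\\
 N\oplus X\to E_\kappa,&\qquad (v,x)\mapsto v+s(x)
\end{align*}
are Lipschitz and inverse to each other.

(b) The space $\ell_\infty(X)$ is injective. Translate the given embedding so that
it sends $0$ to $0$, and apply it in each coordinate. This gives a Lipschitz
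embedding of $\ell_\infty(X)$ into $\ell_\infty(E_\kappa)\cong E_\kappa$. Part (a),
applied to $\ell_\infty(X)$, provides a Banach space $N'$ with
\[
 E_\kappa\sim N'\oplus\ell_\infty(X)\cong N'\oplus\ell_\infty(X)\oplus X
 \sim E_\kappa\oplus X.
\]

(c) As $E_\kappa$ is injective, $X\cong E_\kappa\oplus X_0$ for some Banach space
$X_0$. By \eqref{eq:sum} and (b),
\[
 X\cong E_\kappa\oplus E_\kappa\oplus X_0\cong E_\kappa\oplus X\sim E_\kappa.
 \qedhere
\]
\end{proof}

The space $E_\lambda$ is injective, and Lemma~\ref{lem:isometry} gives a Lipschitz
embedding of it into $E_\kappa$. Since $\kappa\leq\lambda$, the functions that
depend only on a fixed set of $\kappa$ coordinates form a linear copy of $E_\kappa$
in $E_\lambda$. Lemma~\ref{lem:split}(c) therefore yields
\begin{equation}\label{eq:key}
 E_\kappa\sim E_{\kappa^{\aleph_0}}\quad\text{for every infinite cardinal }\kappa.
\end{equation}

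\begin{proof}[Proof of Theorem~\ref{thm:main}]
Taking $\kappa=\aleph_0$ in \eqref{eq:key}, we get
$X=E_{\cc}\sim E_{\aleph_0}\cong\ell_\infty$. This is (i).

For (ii), let $T:X\to\ell_\infty$ be bounded and linear, and write $\mu=\mu_{\cc}$.
Apply Theorem~\ref{thm:YH} to each coordinate of $T$:
\[
 (Tf)_n=\int fg_n\,d\mu+\theta_n(f),\qquad n\geq1.
\]
Here $g_n\in L_1(\mu)$, and there is a set $D_n$ with $\mu(D_n)<2^{-n-1}$ such that
$\theta_n$ annihilates every function vanishing on $D_n$. The complement $A$ of
$\bigcup_nD_n$ has measure at least $1/2$. Together, the set $A$ and the functions
$g_n$ depend on only countably many coordinates. Choose a coordinate $i$ which is
not among these, and put
\[
 f(t)=(-1)^{t(i)}\mathbf{1}_A(t).
\]
Then $\int fg_n\,d\mu=0$ by independence, and $\theta_n(f)=0$ because $f$ vanishes
on $D_n$. So $Tf=0$, while $\|f\|=1$.
\end{proof}

\section{The classification}

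\begin{proof}[Proof of Theorem~\ref{thm:class}]
We first check that $\dens E_\kappa=\kappa^{\aleph_0}$ for every infinite $\kappa$.
An element of $E_\kappa$ is given by a sequence of coordinates and a Borel function
on $\{0,1\}^{\N}$, so $|E_\kappa|\leq\kappa^{\aleph_0}\cdot\cc=\kappa^{\aleph_0}$.
Conversely, the coordinate functions form a bounded $1$-separated subset of
$E_\kappa$ of cardinality $\kappa$. The sequences with terms in this set form a
$1$-separated subset of $\ell_\infty(E_\kappa)\cong E_\kappa$ of cardinality
$\kappa^{\aleph_0}$.

Now let $\kappa_1=\dens L_1(\mu)$ and $\kappa_2=\dens L_1(\nu)$. By
Theorem~\ref{thm:R}(a), $L_\infty(\mu)\cong E_{\kappa_1}$ and
$L_\infty(\nu)\cong E_{\kappa_2}$. Hence (iii) and (iv) are equivalent. The
implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are trivial. If (iv) holds and
$\lambda=\kappa_1^{\aleph_0}=\kappa_2^{\aleph_0}$, then
$E_{\kappa_1}\sim E_\lambda\sim E_{\kappa_2}$ by \eqref{eq:key}. This gives (i).
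\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
Clearly (i) implies (ii). Let $u:X\to\ell_\infty$ be a uniform homeomorphism.
Subdividing segments, we find $L\geq1$ such that, for all $x,y\in X$,
\[
 \|u(x)-u(y)\|\leq L\|x-y\|+L,\qquad \|x-y\|\leq L\|u(x)-u(y)\|+L.
\]
Then $f=u/L$ satisfies (iii) with $a=L^{-2}$ and $\eps=1$.

Assume (iii). The existence of a Lipschitz embedding of $X$ into $\ell_\infty$ is a
special case of \cite[Theorem 5.3]{Kinf}. We include the short argument, which uses
the same rescaling as \cite{SZ}. Write $f=(f_n)$ and put
\[
 g_n(x)=\inf_{y\in X}\big(f_n(y)+\|x-y\|\big).
\]
The upper estimate in (iii) gives $f_n-\eps\leq g_n\leq f_n$, and each $g_n$ is
$1$-Lipschitz. Hence
\[
 g(x)=\Big(\frac{g_n(kx)-g_n(0)}{k}\Big)_{n,k\geq1}
\]
defines a $1$-Lipschitz map of $X$ into $\ell_\infty(\N\times\N)$. By the lower
estimate in (iii),
\[
 \|g(x)-g(y)\|\geq\frac{\|f(kx)-f(ky)\|-\eps}{k}\geq a\|x-y\|-\frac{2\eps}{k}
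\]
for every $k$. So $g$ is a Lipschitz embedding. By Theorem~\ref{thm:R}(b), $X$ has
a subspace isomorphic to $\ell_\infty\cong E_{\aleph_0}$. Now
Lemma~\ref{lem:split}(c) gives (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noninj}]
By Lemma~\ref{lem:isometry}, we may apply Lemma~\ref{lem:split}(a) with
$\kappa=\aleph_0$ and $X=E_{\cc}$. Since $E_{\aleph_0}\cong\ell_\infty$, we obtain
a bounded linear surjection $Q:\ell_\infty\to E_{\cc}$ whose kernel $N$ is a
Lipschitz retract of $\ell_\infty$ and satisfies $\ell_\infty\sim N\oplus E_{\cc}$.

A complement of $N$ in $\ell_\infty$ would be isomorphic to $E_{\cc}$, contrary to
Theorem~\ref{thm:main}(ii). By Theorem~\ref{thm:L}, it follows that $N$ is not
complemented in $N^{**}$. On the other hand, Theorem~\ref{thm:main}(i) gives
\[
 \ell_\infty\sim N\oplus E_{\cc}\sim N\oplus\ell_\infty.
\]
If $Z$ contains a copy of $\ell_\infty$, then $Z\cong Z_0\oplus\ell_\infty$ for
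some $Z_0$, and thus
\[
 Z\sim Z_0\oplus\ell_\infty\oplus N\cong Z\oplus N.
\]

Suppose now that $Z$ is infinite-dimensional and injective, or that $Z$ is a dual
space containing a copy of $c_0$. Then $Z$ contains a copy of $\ell_\infty$, by
Theorem~\ref{thm:R}(b) in the first case and by the theorem of Bessaga and
Pe{\l}czy\'nski \cite{BP} in the second. In both cases $Z$ is complemented in its
bidual. This property is an isomorphic invariant and passes to complemented
subspaces, so $Z\oplus N$ does not have it. Hence $Z\oplus N$ is Lipschitz
isomorphic, but not linearly isomorphic, to $Z$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:noninj} applies to every infinite-dimensional von Neumann algebra,
regarded as a real Banach space. For $Z=\ell_\infty$ it gives an uncomplemented
subspace of $\ell_\infty$ that is Lipschitz isomorphic to the whole space. So
Problem~\ref{problem1} has a negative answer even among the subspaces of
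$\ell_\infty$.
\end{remark}

\begin{remark}
Lemma~\ref{lem:split} needs injectivity in order to extend the barycenter map. It
does not apply to $X=c_0$, and we do not know whether $\ell_\infty\oplus c_0$ is
Lipschitz isomorphic to $\ell_\infty$.
\end{remark}

\end{document}
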